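# Infinity-harmonic functions: the sharp exponent 4/3 at critical points, a Liouville theorem, and dimension-free C^{1,α} estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results on infinity-harmonic functions in ℝ^d, for every d. At a critical point they satisfy the sharp C^{1,1/3} estimate, with an explicit constant. Entire solutions with growth of order less than 4/3 are affine. Finally, they satisfy an interior C^{1,α} estimate whose exponent and constant do not depend on the dimension. All three follow from one inequality for slopes.

## 1. Introduction

Bronzi, Pimentel, Rampasso and Teixeira [BPRT] study the degenerate equation $|Du|^{\theta(x)}F(D^2u)=f$. Their final theorem gives the sharp growth rate $r^{1+1/(1+\theta)}$ at critical points. For $\theta=2$ this rate is $r^{4/3}$, and the equation scales like the infinity Laplacian
$$\Delta_\infty u=\langle D^2u\,Du,Du\rangle$$
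(see also [ART]). Their method imports regularity from the uniformly elliptic equation $F(D^2u)=0$. It cannot reach $\Delta_\infty$, which is elliptic in only one direction.

Viscosity solutions of $\Delta_\infty u=0$ are called *infinity-harmonic*. A long-standing conjecture says that Aronsson's solution [A2]
$$|x_1|^{4/3}-|x_2|^{4/3}\tag{1.1}$$
has the worst possible regularity.

**Previous results.** In the plane, Savin [S] proved $C^1$ regularity, and Evans and Savin [ESa] proved $C^{1,\alpha}$ regularity. A recent preprint of Xu [X] proves planar $C^{1,1/3}$ regularity. It also classifies blow-ups at critical points and blow-downs of planar entire solutions with polynomial growth.

For $d\ge3$, Evans and Smart [ESm] proved everywhere differentiability. The best result we know of is an October 2026 preprint of OpenAI [O]. It gives a $C^{1,\alpha_d}$ estimate, with a non-explicit exponent and a constant that both depend on $d$. This yields growth $r^{1+\alpha_d}$ at critical points, and a Liouville theorem below the order $1+\alpha_d$.

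**New results.** The dimension $d\ge2$ is arbitrary throughout.

**Theorem 1 (sharp estimate at critical points).** *Let $u$ be infinity-harmonic in $B_1\subset\mathbb R^d$, with $|u-u(0)|\le1$ and $Du(0)=0$. Then*
$$|u(x)-u(0)|\le 6|x|^{4/3}\ \text{ in }B_1,\qquad |Du(x)|\le 22|x|^{1/3}\ \text{ in }B_{1/2}.$$

**Theorem 2 (Liouville theorem).** *Let $u$ be infinity-harmonic in $\mathbb R^d$. If $\liminf_{R\to\infty}R^{-k}\sup_{B_R}|u|<\infty$ for some $k<4/3$, then $u$ is affine.*

By (1.1), the exponent $4/3$ is optimal in both theorems, in every dimension.

**Theorem 3 (dimension-free regularity).** *There are absolute constants $\alpha_*>0$ and $C$ such that, for every $d$ and every infinity-harmonic $u$ in $B_1\subset\mathbb R^d$,*
$$|Du(x)-Du(y)|\le C|x-y|^{\alpha_*}\operatorname{osc}_{B_1}u\qquad(x,y\in B_{1/2}).$$

We do not prove the full $C^{1,1/3}$ conjecture. At non-critical points we obtain only the exponent $\alpha_*$, which we do not compute. The proofs use no result of [O] or [X].

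Define the slope
$$S(x,r)=\frac1r\max_{|y-x|\le r}|u(y)-u(x)|.$$
The three theorems follow from the next one.

**Main Theorem.** *For every $a\in(0,1/3)$ there is $q\in(0,1]$, depending only on $a$, with the following property. If $u$ is infinity-harmonic near $\overline B_R(x)\subset\mathbb R^d$, then*
$$S(x,r)^q\le |Du(x)|^q+\big(6\,S(x,R)\,(r/R)^a\big)^q\qquad(0<r\le R).\tag{1.2}$$

**Idea of the proof.** Suppose that $|u|\le|x|^m/m$, with equality somewhere away from the origin, and write $m=1/(1-\beta^2)$. Then $m<4/3$ means exactly that $\cos\pi\beta>0$. Let $\Sigma^+$ be the set of directions of positive contact points, and let $\Sigma^-$ be the set of antipodes of the directions of negative contact points.

A sharp gradient bound shows that nearby points of $\Sigma^+$ and $\Sigma^-$ are at angle at most $\pi\beta$. A barrier argument shows that each point of either set is surrounded by points of the other set at angle exactly $\pi\beta$. These two facts are incompatible when $\cos\pi\beta>0$. The barriers are axially symmetric, so the argument does not see the dimension.

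The gradient bound belongs to the tradition of Modica's and Kröger's comparison estimates [M, K]. The barriers are built from Aronsson's quasiradial solutions [A2] and from the link between the planar equation and the heat equation (see [A1, X]). The anisotropic stretching is that of [ESa].

**Standard facts.** We use the following.

* **(F1)** Continuous viscosity sub- and supersolutions of $\Delta_\infty u=0$ obey the comparison principle on bounded open sets [J].
* **(F2)** Infinity-harmonic functions are locally Lipschitz, and both quantities $r^{-1}\max_{|y-x|=r}\pm(u(y)-u(x))$ are nondecreasing in $r$ [CEG]. Since $u$ is differentiable [ESm], both tend to $|Du(x)|$ as $r\to0$.
* **(F3)** If $u$ is infinity-harmonic near a closed ball, the $p$-harmonic functions with the same boundary values converge uniformly to $u$ as $p\to\infty$ [BDM, J]. They are $C^1$ in the interior [D], and smooth where their gradient is nonzero.

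## 2. A gradient bound

Fix $a\in(0,1/3)$, $q\in(0,1]$ and $A,b>0$. Define
$$G(r)=r\,(b^q+A^qr^{aq})^{1/q},\qquad k=\frac{rG'}{G},\qquad \kappa=1+(1+q)(k-1),\qquad W=\frac{\kappa G}{r}.$$
A dot denotes $r\,d/dr$. Since $k-1=aA^qr^{aq}/(b^q+A^qr^{aq})$, we have
$$0<k-1<a,\qquad 0<\dot k<\dot\kappa<q(k-1).\tag{2.1}$$
Hence $W$ is an increasing diffeomorphism from $(0,\infty)$ onto $(b,\infty)$. With $\kappa,W,G$ evaluated at $\rho$, set
$$F(t,\rho)=\Big(1-\frac1\kappa\Big)\rho^2+\frac{\kappa t^2}{W^2}=\rho^2\Big(1-\frac1\kappa+\frac{t^2}{\kappa G^2}\Big).$$
We also regard $F$ as a function of $t$ and $\ell=\log W(\rho)$.

**Lemma 1.** *Where $|t|\le G(\rho)$,*
$$2(\kappa-1)F_\ell>4F-W^2F_t^2\ge0.\tag{2.2}$$

*Proof.* Put $g=(1-1/\kappa)\rho^2$ and $s=t/W$. Then
$$4F-W^2F_t^2=4g-4\kappa(\kappa-1)s^2=4g(1-t^2/G^2)\ge0.$$
Also $F_\ell=g_\ell+(\kappa_\ell-2\kappa)s^2$. The difference between the first two members of (2.2) is therefore
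$$2(\kappa-1)\kappa_\ell s^2+2\big((\kappa-1)g_\ell-2g\big).$$
Here $\kappa_\ell>0$. Since $\dot\ell=k-1+\dot\kappa/\kappa$, (2.1) gives
$$(\kappa-1)\frac{\dot g}{g}-2\dot\ell=2q(k-1)-\frac{\dot\kappa}{\kappa}>0.\qquad∎$$

**Lemma 2.** *Let $A\ge6$. Let $u$ be infinity-harmonic near $\overline B_1$, with $|u(x)|\le\min\{1,G(|x|)\}$ in $\overline B_1$. For $x\in B_{1/2}$ and $\rho>0$,*
$$|u(x)|<G(\rho)\ \text{ and }\ |x|^2<F(u(x),\rho)\quad\Longrightarrow\quad|Du(x)|\le W(\rho).\tag{2.3}$$

*Proof.* Let $v=v_p$ be the approximations from (F3) on a slightly larger ball. In this proof $d$ and $G$ are fixed and $p\to\infty$. Put $\varepsilon=1/(p-2)$. Where $Dv\neq0$, write
$$w=|Dv|,\qquad \nu=Dv/w,\qquad \ell=\log w,\qquad D\ell=\sigma\nu+\tau\quad(\tau\perp\nu),$$
and define
$$\mathcal Lf=\langle D^2f\,\nu,\nu\rangle+\varepsilon\Delta f+2\tau\cdot Df.$$
The equation and its derivatives say that $\mathcal Lv=0$ and $\mathcal L(\partial_iv)=0$. Let $B$ be the restriction of the quadratic form $D^2v/w$ to $\nu^\perp$. Then $\varepsilon\operatorname{tr}B=-(1+\varepsilon)\sigma$, and
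$$\mathcal L\ell=|\tau|^2+\varepsilon|B|^2-(1+\varepsilon)\sigma^2\ge|\tau|^2+K_p\sigma^2,\qquad K_p\to\infty.\tag{2.4}$$

*Step 1: a rough bound.* Let $\zeta=1-|x|^2$. At a positive maximum of $w\zeta e^{v^2/2}$ in $B_1$ we have $\tau=2x^\perp/\zeta$, where $x^\perp=x-(x\cdot\nu)\nu$. At that point, (2.4) gives
$$0\ge\zeta^2\mathcal L\big(\ell+\log\zeta+v^2/2\big)\ge w^2\zeta^2-4(1+\varepsilon)|x|^2-(2+2\varepsilon d)\zeta.$$
Thus $w\zeta\le2+o(1)$ there, and $w\zeta\le2e^{1/2}+o(1)$ everywhere in $B_1$. For large $p$ it follows that
$$w<4.5<6\cdot2^{-1/3}<W(1/2)\qquad\text{in }\overline B_{1/2}.$$

*Step 2: the maximum principle.* At points of $B_{1/2}$ where $w>b$, put $\rho=W^{-1}(w)$. By Step 1, $\rho<1/2$. Let
$$\Omega_p=\{x\in B_{1/2}: w>b,\ |v|<G(\rho)\},\qquad P=|x|^2-F(v,\rho).$$
We claim that, for each $\delta>0$, we have $P>-\delta$ in $\Omega_p$ when $p$ is large.

In $\Omega_p$ we have $F\le\rho^2$. So on $\{P\le-\delta\}$,
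$$|x|^2+\delta\le\rho^2<\tfrac14,\qquad |v|\le G(|x|)+o(1)\le G(\rho)-c_\delta,$$
with $c_\delta>0$. This set is therefore a compact subset of $\Omega_p$. If it is nonempty along a sequence $p\to\infty$, then $P$ has an interior minimum. At the minimum, $(v,\rho)$ lies in a fixed compact set on which (2.2) holds. In particular $F_\ell$ is bounded below by a positive constant.

The condition $DP=0$ reads
$$2x^\perp=F_\ell\,\tau,\qquad 2x\cdot\nu=wF_t+F_\ell\,\sigma.$$
So $\tau$ and $\sigma$ are bounded. Using $w^2F_{tt}=2\kappa$, $4\tau\cdot x=2F_\ell|\tau|^2$ and (2.4), we obtain
$$0\le\mathcal LP\le2-2\kappa+F_\ell|\tau|^2-K_pF_\ell\,\sigma^2+O(|\sigma|+\varepsilon).\tag{2.5}$$
This forces $\sigma\to0$. Consequently
$$F_\ell^2|\tau|^2=4|x|^2-4(x\cdot\nu)^2\le4F-w^2F_t^2+o(1).$$
Multiplying (2.5) by $F_\ell$ now contradicts (2.2). The claim follows.

*Step 3: the limit.* Suppose that the hypotheses in (2.3) hold at $(x_0,\rho_0)$. Then there are $\delta>0$ and a fixed ball around $x_0$ in which, for large $p$,
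$$|v|<G(\rho_0),\qquad |x|^2\le F(v,\rho_0)-\delta.$$
By (2.2), $F(v,\cdot)$ increases on $[\rho_0,\infty)$. A point of this ball with $w>W(\rho_0)$ would therefore lie in $\Omega_p$ and have $P\le-\delta$. Step 2 excludes this. So $v$ is $W(\rho_0)$-Lipschitz in the ball, and so is its limit $u$. ∎

## 3. Barriers

In this section
$$0<\beta\le\tfrac12,\qquad m=\frac1{1-\beta^2},\qquad\alpha=m-1=m\beta^2.$$

### 3.1 Planar solutions

Identify $\mathbb R^2$ with $\mathbb C$. Let $h(\rho,\phi)$ be smooth and even in $\phi$, and suppose that
$$\rho h_\rho+mh_{\phi\phi}=0.\tag{3.1}$$
Define
$$z=-\rho^{-\alpha}e^{-i\beta\phi}(h_{\phi\phi}+i\beta h_\phi),\qquad \xi=\rho^\alpha e^{-i\beta\phi},\qquad \mathcal U=-h_{\phi\phi}-\beta^2h=\xi\cdot z-\beta^2h.\tag{3.2}$$
Since $\rho h_\rho-\alpha h=m\,\mathcal U$, differentiation gives
$$z_\phi=\rho^{-\alpha}e^{-i\beta\phi}\,\mathcal U_\phi,\qquad \rho z_\rho=\rho^{-\alpha}e^{-i\beta\phi}\big(\rho\,\mathcal U_\rho-im\beta\,\mathcal U_\phi\big).$$
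Hence
$$d\mathcal U=\xi\cdot dz,\qquad \det\frac{\partial z}{\partial(\rho,\phi)}=m\beta\rho^{-1-2\alpha}\,\mathcal U_\phi^2.\tag{3.3}$$
Where $\mathcal U_\phi\ne0$, $\mathcal U$ is locally a smooth function of $z$, with gradient $\xi$. Its gradient lines are the curves $\rho=\text{const}$, along which $|\xi|$ is constant. So it is infinity-harmonic.

### 3.2 The basic barrier

For $h=\rho^m\cos\phi$ we get
$$z=\rho e^{-i\beta\phi}(\cos\phi+i\beta\sin\phi)=\rho N(\phi)e^{i\Theta(\phi)},\qquad \mathcal U=\frac{\rho^m}{m}\cos\phi,\qquad |z_\phi|=\frac\rho m|\sin\phi|,$$
where
$$N^2=\cos^2\phi+\beta^2\sin^2\phi,\qquad\Theta'=\beta(N^{-2}-1),\qquad\Theta(0)=0,\qquad\Theta(\pi)=\pi-\pi\beta.\tag{3.4}$$

Fix a unit vector $e\in\mathbb R^d$, and let $\theta$ denote the angle from $e$. For unit vectors $\omega\perp e$ and $0\le\phi\le\pi$, set
$$X(\rho,\phi,\omega)=(\operatorname{Re}z)\,e+(\operatorname{Im}z)\,\omega,\qquad U(X)=\mathcal U(\rho,\phi).$$
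This defines continuous functions $U$ and $\rho$ on the closed cone $\mathcal C=\{\theta\le\pi-\pi\beta\}$. We have $U=|x|^m/m$ on the axis $\theta=0$, and $U=-|x|^m/m$ on $\partial\mathcal C$.

*The function $U$ is a subsolution in the interior of $\mathcal C$.* Off the axis it is a smooth solution, because an axially symmetric function and its planar profile have the same infinity Laplacian. On the axis it is $C^1$ with $DU=\rho^\alpha e$, and its restriction to the axis is convex. So every test function $\varphi$ touching from above there has $D\varphi$ parallel to $e$ and $\varphi_{ee}\ge0$.

We will use
$$\partial_\theta U=-\beta\rho^m\sin\phi,\qquad m|U|\le|x|^m\exp\big(-\tfrac14\beta^2\sin^4\phi\big).\tag{3.5}$$
The first formula is $\partial_\theta U=\xi\cdot iz$. For the second, regard $\log(m|U|/|x|^m)$ as a function of $s=\cos^2\phi$. It vanishes at $s=1$, and its derivative is $\beta^2(1-s)/(2sN^2)\ge\beta^2(1-s)/2$.

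To obtain uniformity as $\beta\to0$, we use the *stretched map*
$$\hat z=(\operatorname{Re}z,\ \beta^{-1}\operatorname{Im}z).$$
It extends smoothly to $\beta=0$, where it equals $\rho(\cos\phi,\ \sin\phi-\phi\cos\phi)$. For every $\beta\in[0,\frac12]$ it is nonvanishing and injective on $(0,\infty)\times[-\pi,\pi]$. For $\beta>0$ this follows from (3.4). For $\beta=0$ it follows from homogeneity, because the Jacobian is $\rho\sin^2\phi$ and the second component has the sign of $\phi$.

By compactness, $\rho$ is comparable to $|\hat z|$, and it is a uniformly continuous function of $(\hat z,\beta)$ on bounded sets. A rotation of $z$ by an angle $o(\beta)$ acts on $\hat z$ as a matrix $I+o(1)$. Together with homogeneity and (3.5), this gives:

**(R)** *If two points of $\mathcal C\setminus\{0\}$ have the same norm and their angles $\theta$ differ by $o(\beta)$, then their values of $\rho$ have ratio $1+o(1)$. If these values are bounded, their values of $U$ differ by $o(\beta^2)$.*

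### 3.3 Perturbed barriers

**Lemma 3.** *Let $J(\rho,\phi)$ be a solution of (3.1) that is even in $\phi$ and smooth in $(\rho,\phi,\beta)$ for $\beta\in[0,\frac12]$. Fix $\rho_0,\eta\in(0,1)$ and $M,\delta>0$, and let*
$$\mathcal D=\{X(\rho,\phi,\omega):\rho_0\le\rho\le1,\ 0\le\phi\le\pi-\eta\}.$$
*There is $\varepsilon_0>0$, independent of $\beta$ and $d$, with the following property. For $0<\varepsilon\le\varepsilon_0$ and $y\perp e$ with $|y|\le M$, there is a subsolution $V$ near $\mathcal D$ such that*
$$|V-U-\varepsilon\beta^2\mathcal J|\le\delta\varepsilon\beta^2\ \text{ on }\mathcal D,\qquad\text{where }\ \mathcal J=J-\rho^\alpha\,\frac{\sin\beta\phi}{\beta}\,\omega\cdot y.$$

*Proof.* Apply (3.2) to $h=\rho^m\cos\phi-\varepsilon J$ on the rectangle
$$Q=[\rho_0/2,2]\times[-\pi+\eta/2,\pi-\eta/2].$$
The resulting stretched map $\hat z_\varepsilon$ is smooth in all variables, including $\beta\in[0,\frac12]$. The smooth function $\mathcal U_\phi/\phi$ is negative on $Q$ for $\varepsilon=0$, hence also for small $\varepsilon$. By (3.3), the Jacobian of $\hat z_\varepsilon$ is positive where $\phi\ne0$.

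Near $\phi=0$, the first component $t$ of $\hat z_\varepsilon$ has $t_\rho$ close to $1$, so $(t,\phi)$ are local coordinates. At fixed $t$, the $\phi$-derivative of the second component is the Jacobian divided by $t_\rho$. The second component is therefore strictly increasing in $\phi$. Away from $\phi=0$ we can use the inverse function theorem. It follows that $\hat z_\varepsilon$ is injective on all subsets of $Q$ of some fixed small diameter.

Since $\hat z_0$ is injective, compactness shows that $\hat z_\varepsilon$ is injective on $Q$ for small $\varepsilon$, uniformly in $\beta$. Its inverse is uniformly continuous, jointly with the parameters $(\beta,\varepsilon)$. By homotopy invariance of the degree, its image contains a neighborhood of fixed size of $\hat z_0([\rho_0,1]\times[-\pi+\eta,\pi-\eta])$.

Thus $\mathcal U$ is a function of $z$, and it is even in $\operatorname{Im}z$. Rotating about $e$ gives a function $U_\varepsilon(x)$. By (3.2) and (3.3),
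$$DU_\varepsilon=\rho^\alpha(\cos\beta\phi\;e-\sin\beta\phi\;\omega),\qquad\partial_\varepsilon U_\varepsilon=\beta^2J(\rho,\phi),$$
where $(\rho,\phi,\omega)$ are the parameters of $x$ for the perturbed map. These formulas hold off the axis and extend to it by continuity. The argument of §3.2 shows that $U_\varepsilon$ is a subsolution.

Set $V(x)=U_\varepsilon(x+\varepsilon\beta y)$. Then $\partial_\varepsilon V=\beta^2\mathcal J$, evaluated at the perturbed parameters of $x+\varepsilon\beta y$. In stretched coordinates the translation has length at most $M\varepsilon$. So $V$ is defined near $\mathcal D$, and the perturbed values of $\rho$ and $\phi\,\omega$ tend to the unperturbed ones as $\varepsilon\to0$. This convergence is uniform in $x\in\mathcal D$, $y$, $\beta$ and $d$. Integrating in $\varepsilon$ proves the lemma. ∎

## 4. Proof of the Main Theorem

### 4.1 Normalization

Fix $a\in(0,1/3)$. Suppose that (1.2) fails for a sequence $q=q_n\to0$, for functions $u=u_n$ in dimensions $d=d_n$. We omit the index $n$. In this section $o(\cdot)$ and $O(\cdot)$ refer to $n\to\infty$, and statements are made for large $n$.

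Normalize so that $x=0$, $R=1$, $u(0)=0$ and $S(0,1)=1$. Choose $b>|Du(0)|$ so close to $|Du(0)|$ that
$$A^q:=\sup_{0<r\le1}\frac{S(0,r)^q-b^q}{r^{aq}}>6^q.$$
Since $S(0,r)<b$ for small $r$, the supremum is attained at some $\bar r>0$. Thus $|u|\le G(|x|)$ in $\overline B_1$, with equality at a point of norm $\bar r$. Moreover $6\bar r^{\,a}<1$, so $\bar r<1/216$. Lemma 2 applies.

Now replace $u(x)$ and $G(r)$ by
$$\frac{u(\bar rx)}{\bar rG'(\bar r)}\qquad\text{and}\qquad\frac{G(\bar rr)}{\bar rG'(\bar r)},$$
and define $k,\kappa,W,F$ from the new $G$. The bound $|u|\le G(|x|)$ and the implication (2.3) are invariant under this scaling. They now hold in $B_{100}$. We also have $G'(1)=1$, and $|u|=G(1)$ at some unit vector.

Put $m=k(1)$, and define $\beta>0$ by $m=1/(1-\beta^2)$. Then $\beta^2<a/(1+a)<1/4$. Fix $\beta_*$ with $\sqrt{a/(1+a)}<\beta_*<1/2$.

By (2.1), $|k(r)-m|\le Cq\beta^2|\log r|$ on $(0,2]$. Since $G(1)=1/m$, integration gives $0\le\log(mG(r)/r^m)\le Cq\beta^2\log^2r$. Therefore
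$$\begin{aligned}G(r)&=r^m/m+o(\beta^2)&&\text{uniformly on }[0,2],\\ \kappa(r)&=m+o(\beta^2)&&\text{locally uniformly on }(0,2].\end{aligned}\tag{4.1}$$

**Definition.** A sequence of unit vectors $e$ belongs to $\Sigma^\pm$ if there are radii $r\le1$, bounded away from zero, such that
$$\pm u(\pm re)=r^m/m+o(\beta^2).$$

The substitution $u(x)\mapsto-u(-x)$ preserves our hypotheses and exchanges $\Sigma^+$ and $\Sigma^-$. Applying it for those $n$ where it is needed, we may assume that $\Sigma^+\neq\emptyset$. By the same symmetry, each lemma below has a version with the signs exchanged.

Replacing $\beta$ by an equivalent sequence $\beta(1+o(1))$, and changing $m$ accordingly, affects neither (4.1) nor the sets $\Sigma^\pm$. It also does not affect the statements of Lemmas 5 and 6.

### 4.2 Contact propagates inward

**Lemma 4.** *Let $e\in\Sigma^+$. After replacing $\beta$ by an equivalent sequence, there is a constant $\rho_*\in(0,1)$ such that the barrier $U$ with axis $e$ satisfies*
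$$u\ge U-o(\beta^2)\quad\text{uniformly on }\mathcal C\cap\{\rho\le\rho_*\}.$$
*In particular, $u(se)=s^m/m+o(\beta^2)$ for $0<s\le\rho_*$.*

*Proof.* Let $r$ be the radius in the definition of $\Sigma^+$. For fixed $\lambda\in(1,2)$, (4.1) gives
$$\frac{F(u(re),\lambda r)}{r^2}=\beta^2\lambda^2+(1-\beta^2)\lambda^{-2\alpha}+o(\beta^2)\ge1+\beta^2\big(\lambda^2-1-2\log\lambda+o(1)\big)>1.$$
A diagonal choice gives radii $R>r$ with $R/r\to1$ and
$$r^2<F(u(re),R).\tag{4.2}$$
Replace $\beta$ by the equivalent sequence for which $m=\kappa(R)$. Then we have the exact identities
$$F(G(R)\cos\phi,R)=R^2N(\phi)^2,\qquad W(R)=mG(R)/R.\tag{4.3}$$

Choose $\phi_0\in(0,\pi/2)$ with $RN(\phi_0)=r$. Then $\phi_0\to0$, and $\theta_0:=\Theta(\phi_0)=o(\beta)$ by (3.4). For a unit vector $\omega\perp e$, consider the curve $\gamma$ in the $(e,\omega)$ half-plane with polar coordinates
$$|\gamma(\phi)|=RN(\phi),\qquad\theta=\Theta(\phi)-\theta_0\qquad(\phi_0\le\phi\le\pi).$$
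It starts at $re$, and $|\gamma'|=(R/m)\sin\phi$. Put
$$\psi(\phi)=u(\gamma(\phi))-G(R)\cos\phi.$$
Since $u(re)>0$, (4.2) and (4.3) give $\psi(\phi_0)>0$.

For $\phi<\pi$ we have $|u(\gamma)|\le G(|\gamma|)<G(R)$. Whenever also $|u(\gamma)|>G(R)|\cos\phi|$, (2.3) and (4.3) give $|Du(\gamma)|\le W(R)$, and hence
$$\psi'\ge-W(R)|\gamma'|+G(R)\sin\phi=0.$$
This applies when $\phi\le\pi/2$ and $\psi>0$, so $\psi$ stays positive on $[\phi_0,\pi/2]$. It also applies when $\phi\ge\pi/2$ and $\psi<0$, so $\psi$ cannot become negative afterwards. Thus $\psi\ge0$ on the whole curve. By (4.1) and (R),
$$u\ge U-o(\beta^2)\tag{4.4}$$
on all these curves, uniformly in $\omega$.

Inequality (4.4) also holds on the set
$$T=\{|x|\le R,\ \pi-\pi\beta-\theta_0\le\theta\le\pi-\pi\beta\}.$$
Indeed, there $u\ge-G(|x|)$, while $U=-|x|^m/m+o(\beta^2)$ by (R).

Let $E$ be the union of the segments joining the origin to the points of the curves $\gamma$, over all $\omega$. Its boundary lies in the union of these curves and $T$. By (F1), (4.4) holds in $E$. By (R), $E\cup T$ contains $\mathcal C\cap\{\rho\le R/2\}$. This proves the first assertion. The second follows from $u\le G(|x|)$ and (4.1). ∎

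### 4.3 An upper bound for the angle between contacts

**Lemma 5.** *If $e\in\Sigma^+$, $f\in\Sigma^-$ and $\angle(e,f)=O(\beta)$, then $\angle(e,f)\le\pi\beta+o(\beta)$.*

*Proof.* Take $\beta$ and $U$ from Lemma 4. We need only consider indices for which $\angle(e,f)>\pi\beta$. For these, the point $-sf$ lies in $\mathcal C$, and its stretched norm is $O(s)$.

Fix $s>0$ so small that $\rho(-sf)\le\rho_*$ and that Lemma 4 for $f$ gives $u(-sf)=-s^m/m+o(\beta^2)$. Then
$$U(-sf)\le-s^m/m+o(\beta^2).$$
By (3.5), the parameter $\phi$ of this point tends to $\pi$. By (3.4), its angle from $e$ is $\pi-\pi\beta+o(\beta)$. ∎

### 4.4 Each contact is surrounded by contacts of the other sign

**Lemma 6.** *Let $e\in\Sigma^+$, let $y\perp e$ be a bounded sequence of vectors, and fix $c\in(0,1]$. Then there is $f\in\Sigma^-$ of the form*
$$f=\cos\vartheta\;e-\sin\vartheta\;\omega,\qquad\vartheta=\pi\beta+o(\beta),$$
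*where $\omega\perp e$ is a unit vector with $\omega\cdot y\le c$.*

*Proof.* Take $\beta$, $U$ and $\rho_*$ from Lemma 4. Within this proof, replace $u$ by $\rho_*^{-m}u(\rho_*x)$. Then
$$|u|\le|x|^m/m+o(\beta^2)\ \text{ in }\overline B_1,\qquad u\ge U-o(\beta^2)\ \text{ on }\mathcal C\cap\{\rho\le1\}.\tag{4.5}$$

Let $|y|\le M$. Fix $\mu\in(\beta_*,1/2)$ and put $\Lambda=(2+\pi M)/\cos\pi\mu$. Choose constants $0<\rho_0<\rho_1<1$ such that
$$\Lambda\rho_1^{\mu^2-\beta_*^2}\le c/3,\qquad\Lambda\rho_0/\rho_1\le c\rho_1/3.$$
Each of the three terms of
$$J=c\rho^\alpha\cos\beta\phi-\Lambda\rho^{m\mu^2}\cos\mu\phi-\Lambda(\rho_0/\rho)^m\cosh\phi$$
solves (3.1). Fix $\eta\in(0,1)$, and let $\mathcal D$ and $\mathcal J$ be as in Lemma 3. The function $\mathcal J$ is uniformly bounded on $\mathcal D$ and has the following signs.

* On the faces $\rho=1$ and $\rho=\rho_0$, we have $\mathcal J\le1+\pi M-\Lambda\cos\pi\mu=-1$.
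* On the face $\phi=\pi-\eta$, we have $\beta^{-1}\sin\beta\phi\ge1$. Hence $\mathcal J\le-\rho_0^2$ on the part where $\omega\cdot y\ge c$.
* At the interior point $\rho_1e$, we have $\mathcal J\ge\frac23c\rho_1^\alpha-\frac13c\rho_1\ge\frac13c\rho_1$.

The rest of $\partial\mathcal D$ lies in the nonempty compact set
$$\Gamma_\eta=\{X(\rho,\pi-\eta,\omega):\rho_0\le\rho\le1,\ \omega\cdot y\le c\}.$$
We claim that
$$\limsup_{n\to\infty}\ \beta^{-2}\min_{\Gamma_\eta}(u-U)\le0.\tag{4.6}$$

Suppose instead that $u\ge U+c_1\beta^2$ on $\Gamma_\eta$ along a subsequence, with $c_1>0$. Apply Lemma 3 with $\delta=\frac12\min\{\rho_0^2,c\rho_1/3\}$. Fix $\varepsilon>0$, independent of $n$, so small that $V\le U+c_1\beta^2$ on $\mathcal D$. Then $V\le u$ on $\Gamma_\eta$. On the rest of $\partial\mathcal D$, (4.5) gives $V\le U-\delta\varepsilon\beta^2\le u$ for large $n$. By (F1),
$$u(\rho_1e)\ge V(\rho_1e)\ge\rho_1^m/m+\delta\varepsilon\beta^2.$$
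This contradicts (4.5) and proves (4.6).

The constant $\rho_0$ does not depend on $\eta$. A diagonal choice therefore gives $\eta\to0$ and points $x=X(\rho,\pi-\eta,\omega)\in\Gamma_\eta$ such that $u(x)\le U(x)+o(\beta^2)$, with $|x|$ bounded away from zero. By (3.4), $\angle(x,e)=\pi-\vartheta$ with $\vartheta=\pi\beta+o(\beta)$. By (R) and (4.5), $u(x)=-|x|^m/m+o(\beta^2)$. Take $f=-x/|x|$. ∎

### 4.5 The contradiction

Let $c=\pi^{-1}\cos\pi\beta_*$ and take $e_0\in\Sigma^+$. We construct $e_1\in\Sigma^-$, $e_2\in\Sigma^+$ and $e_3\in\Sigma^-$. To obtain $e_{j+1}$, apply Lemma 6, or its symmetric version, to $e_j$ and
$$y_j=-\beta^{-1}\big(e_0-(e_0\cdot e_j)e_j\big).$$
By induction $\angle(e_0,e_j)=O(\beta)$, so $y_j$ is bounded. The lemma gives
$$e_0\cdot e_{j+1}=\cos\vartheta\;e_0\cdot e_j+\beta\sin\vartheta\;\omega\cdot y_j\le\cos(\pi\beta)\,e_0\cdot e_j+\pi c\beta^2+o(\beta^2).$$
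Since $0<\cos\pi\beta\le1$, three steps yield
$$e_0\cdot e_3\le\cos^3\pi\beta+3\beta^2\cos\pi\beta_*+o(\beta^2).$$
On the other hand, Lemma 5 gives $e_0\cdot e_3\ge\cos\pi\beta-o(\beta^2)$. Using $\sin\pi\beta\ge2\beta$, we conclude that
$$4\beta^2\cos\pi\beta_*\le\cos\pi\beta\,\sin^2\pi\beta\le3\beta^2\cos\pi\beta_*+o(\beta^2).$$
This is impossible, because $\cos\pi\beta_*>0$. The Main Theorem is proved. ∎

## 5. Proofs of Theorems 1–3

**Proof of Theorem 1.** When $Du(0)=0$, the exponent $q$ cancels in (1.2), which becomes $S(0,r)\le6S(0,R)(r/R)^a$. Let $R\uparrow1$ and $a\uparrow1/3$. This gives $S(0,r)\le6r^{1/3}$. For $0<|x|<1/2$, (F2) then gives
$$|Du(x)|\le S(x,|x|)\le6(2^{4/3}+1)|x|^{1/3}\le22|x|^{1/3}.\qquad∎$$

For the other two theorems we use a quantitative form of an argument of Crandall and Evans [CE].

**Lemma 7.** *Let $u$ be infinity-harmonic near $\overline B_r(x)$, with $|Du|\le K$ in this ball, and let $L=|Du(x)|$. There is a unit vector $e$ such that, for $|y|\le r$,*
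$$|u(x+y)-u(x)-Ke\cdot y|\le(K-L)r+\frac{K|y|^2}{2r}+2\sqrt{K^2-L^2}\,|y|.$$

*Proof.* Assume that $x=0$ and $u(0)=0$. By (F2), there are unit vectors $e,f$ with $u(re)\ge Lr$ and $u(-rf)\le-Lr$. Then $2L\le K|e+f|$, so $K|e-f|\le2\sqrt{K^2-L^2}$. The Lipschitz bound, together with $|y-re|\le r-e\cdot y+|y|^2/(2r)$ and its analogue for $-f$, gives
$$Ke\cdot y-(K-L)r-\frac{K|y|^2}{2r}\le u(y)\le Kf\cdot y+(K-L)r+\frac{K|y|^2}{2r}.\qquad∎$$

**Proof of Theorem 2.** Choose $a\in(0,1/3)$ with $a>k-1$. Along a sequence $R\to\infty$ we have $S(0,R)R^{-a}\to0$. So (1.2) gives $S(0,r)\le L:=|Du(0)|$ for all $r$. Hence, for every $x$,
$$|Du(x)|\le\lim_{r\to\infty}S(x,r)\le L.$$
Apply Lemma 7 at the origin with $K=L$, and let $r\to\infty$ along a sequence for which the vectors $e$ converge. This shows that $u$ is affine. ∎

**Proof of Theorem 3.** All constants in this proof are absolute. Assume that $\operatorname{osc}_{B_1}u\le1$ and fix $x\in B_{1/2}$. Then $L:=|Du(x)|\le S(x,1/5)\le5$.

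Take $q$ from the Main Theorem for $a=1/4$, and put $\gamma=q/4$. Since $t\mapsto t^{1/q}$ is Lipschitz on bounded intervals, (1.2) gives
$$S(x,r)\le L+Cr^\gamma\qquad(r\le1/5).$$
For $r\le1/100$ and $x'\in\overline B_r(x)$, it follows that
$$|Du(x')|\le S(x',\sqrt r)\le(1+2\sqrt r)\,S(x,\sqrt r+r)\le L+Cr^{\gamma/2}.$$

Apply Lemma 7 with $K=L+Cr^{\gamma/2}$ and $|y|\le h:=r^{1+\gamma/4}$. Each of the three error terms is at most $Cr^{1+\gamma/2}$. Put $\alpha_*=\gamma/(4+\gamma)$. For every $h$ below an absolute constant $h_0$, we obtain a vector $P_h$ with
$$|u(x+y)-u(x)-P_h\cdot y|\le Ch^{1+\alpha_*}\qquad(|y|\le h).$$
Thus $|P_h-P_{h/2}|\le Ch^{\alpha_*}$, and $P_h\to Du(x)$ as $h\to0$. Summing over dyadic scales gives
$$|u(x+y)-u(x)-Du(x)\cdot y|\le C|y|^{1+\alpha_*}\qquad(|y|\le h_0).$$

For $x,x'\in B_{1/2}$ with $|x-x'|\le h_0/2$, compare the expansions at $x$ and $x'$ on the ball $B_{|x-x'|}(x)$. This yields $|Du(x)-Du(x')|\le C|x-x'|^{\alpha_*}$. For the remaining pairs the estimate follows from $|Du|\le5$. ∎

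## References

[A1] G. Aronsson, On the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$, *Ark. Mat.* 7 (1968).

[A2] G. Aronsson, On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$, *Manuscripta Math.* 47 (1984).

[ART] D. Araújo, G. Ricarte, E. Teixeira, Geometric gradient estimates for solutions to degenerate elliptic equations, *Calc. Var. PDE* 53 (2015).

[BDM] T. Bhattacharya, E. DiBenedetto, J. Manfredi, Limits as $p\to\infty$ of $\Delta_pu_p=f$ and related extremal problems, *Rend. Sem. Mat. Univ. Politec. Torino*, special issue (1989).

[BPRT] A. Bronzi, E. Pimentel, G. Rampasso, E. Teixeira, Regularity of solutions to a class of variable-exponent fully nonlinear elliptic equations, *J. Funct. Anal.* 279 (2020).

[CE] M. Crandall, L. C. Evans, A remark on infinity harmonic functions, *Electron. J. Differ. Equ. Conf.* 6 (2001).

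[CEG] M. Crandall, L. C. Evans, R. Gariepy, Optimal Lipschitz extensions and the infinity Laplacian, *Calc. Var. PDE* 13 (2001).

[D] E. DiBenedetto, $C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations, *Nonlinear Anal.* 7 (1983).

[ESa] L. C. Evans, O. Savin, $C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions, *Calc. Var. PDE* 32 (2008).

[ESm] L. C. Evans, C. Smart, Everywhere differentiability of infinity harmonic functions, *Calc. Var. PDE* 42 (2011).

[J] R. Jensen, Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient, *Arch. Rational Mech. Anal.* 123 (1993).

[K] P. Kröger, On the spectral gap for compact manifolds, *J. Differential Geom.* 36 (1992).

[M] L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, *Comm. Pure Appl. Math.* 38 (1985).

[O] OpenAI, Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions, preprint, October 2026, github.com/openai/math.

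[S] O. Savin, $C^1$ regularity for infinity harmonic functions in two dimensions, *Arch. Rational Mech. Anal.* 176 (2005).

[X] K. Xu, Infinity-harmonic functions and inverse mean curvature flow clusters, arXiv:2607.06698.
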